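# Affine Toda equations on the punctured plane: classification, connection formulae and positive energy representations in all affine types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guest and Otofuji matched positive energy representations of $\widehat{\mathfrak{sl}}_{n+1}$ with global solutions of the tt\*-Toda equations. We extend this correspondence to every affine type and determine the asymptotics of the solutions at both ends. We classify all solutions on $\mathbb C^*$, proving a conjecture of Guest and Ho. We prove the ADE connection formulae that Fateev derived from quantum field theory, and extend them to every face of the Weyl alcove.

## 1. Introduction

Let $\mathfrak a$ be a Euclidean space of dimension $l$. Let it be spanned by vectors $\alpha_0,\dots,\alpha_l$ for which $2(\alpha_i,\alpha_j)/(\alpha_j,\alpha_j)$ is the Cartan matrix of an affine Kac–Moody algebra $\widehat{\mathfrak g}$, twisted or not. Write $\sum n_i\alpha_i=0$ with coprime positive integers $n_i$, and put $h=\sum n_i$ and $\alpha(w)=(\alpha,w)$. We study

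$$2w_{t\bar t}=-\sum_{i=0}^l n_i e^{-2\alpha_i(w)}\alpha_i,\qquad w:\mathbb C^*\to\mathfrak a. \tag{T}$$

Other positive coefficients reduce to these by translating $w$ and dilating $t$. Put

$$r=|t|,\qquad p_i(m)=1+\alpha_i(m),\qquad \mathcal A=\{m\in\mathfrak a: p_i(m)\ge0\text{ for all }i\}.$$

### 1.1 Previous results

* Guest and Otofuji [GO, Theorem 4.4, Corollary 4.5] relate solutions, Stokes data and representations in type $A_n$. Their solutions satisfy $w_i+w_{n-i}=0$.
* In type $A_n$, solutions are classified by work of Guest–Its–Lin [GIL1, GIL2], Mochizuki [Mo] and Li–Mochizuki [LM]. Connection formulae under the above symmetry are proved in [GIL2], extending [TW]. On $\partial\mathcal A$, [GIL2] gives only the leading term at $0$. Further terms for $n=3$ are in [GIL1].
* For any simple Lie algebra, Guest and Ho [GH] construct solutions near $0$. They show that the Stokes data lie in Steinberg's cross-section and compute their conjugacy class. They conjecture that the resulting polytope parametrizes the solutions on $\mathbb C^*$.
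* Mizuno [Mi] realizes the fusion rings of all affine types through Steinberg's cross-section and rotation-fixed flag configurations. This generalizes the algebraic side of [GO]; it is not a result about solutions of (T).
* For ADE types and $m$ in the interior of $\mathcal A$, Fateev [F, §4] derived connection formulae non-rigorously, from expectation values and form factors of quantum Toda theory. I know of no previous proof for general ADE type.

### 1.2 New results

**Theorem 1 (all affine types).** *Every smooth solution of (T) on $\mathbb C^*$ is radial and decays exponentially at infinity. The limit $m=-\lim_{r\to0}rw'(r)$ exists, and $w\mapsto m$ is a bijection from the set of all solutions onto $\mathcal A$.*

Write $w_m$ for the solution with parameter $m$. By uniqueness, a diagram symmetry fixes $w_m$ exactly when it fixes $m$. Theorem 1 therefore contains the conjecture of [GH].

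Now let the $\alpha_i$ be the simple roots and the lowest root $\alpha_0$ of a simple Lie algebra $\mathfrak g$ of type ADE, with $l\ge2$ and $(\alpha_i,\alpha_i)=2$. Let $G$ be the simply connected group, $\mathfrak h=\mathfrak a\otimes\mathbb C$, $T=\exp\mathfrak h$, and $\rho$ the Weyl vector. Put $\xi=(m+\rho)/h$.

Let $Q_a$ be the $\mathfrak g$-character of the $a$-th fundamental Kirillov–Reshetikhin module, and set

$$s_a(m)=Q_a(e^{2\pi \mathrm i\xi}),\qquad \ell_a=ds_a|_{m=0}\in\mathfrak h^*\qquad(1\le a\le l).$$

Let $(L_a)$ be the Perron–Frobenius vector of the finite Dynkin diagram, normalized by $\sum L_a^2=2h$. Put $\kappa=\prod n_i^{n_i/2h}$, define $b_0\in\mathfrak a$ by $e^{\alpha_i(b_0)}=\sqrt{n_i}/\kappa$, and set

$$b(m)=m\log\frac h\kappa+b_0+\frac12\sum_{\substack{\beta>0\\0<\beta(\xi)<1}}\beta\,\log\frac{\Gamma(\beta(\xi))}{\Gamma(1-\beta(\xi))},$$

where $\beta$ runs over positive roots.

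For $m\in\mathcal A$ let $J=\{j:p_j(m)=0\}$ and $\mathfrak a_J=\operatorname{span}\{\alpha_j:j\in J\}$. Let $\pi_J$ be the orthogonal projection onto $\mathfrak a_J^\perp$. Define $\rho_J=\sum_{j\in J}c_j\alpha_j$ and $y_J\in\mathfrak a_J$ by

$$\alpha_j(\rho_J)=1,\qquad e^{2\alpha_j(y_J)}=2n_j/c_j\qquad(j\in J).$$

Here $c_j>0$, because $\rho_J$ is the Weyl vector of a finite root system.

**Theorem 2 (connection formulae).** *For every $m\in\mathcal A$ the following hold.*

**(a)** *The Stokes multipliers of $w_m$, as defined in §§3 and 5, are the numbers $s_a(m)$. The connection matrix between the two irregular poles is the identity.*

**(b)** *As $r\to0$,*
$$w_m=-m\log r+\rho_J\log\log(1/r)+y_J+\pi_Jb(m)+o(1).$$
*In particular, $w_m=-m\log r+b(m)+o(1)$ for interior $m$.*

**(c)** *The $\ell_a$ form a basis of $\mathfrak h^*$. There is $\delta>0$ such that, for every $a$, as $r\to\infty$,*
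$$\ell_a(w_m(r))=s_a(m)K_0(2L_ar)+O(e^{-(2L_a+\delta)r}),$$
*where $K_0$ is the modified Bessel function.*

Every other affine type is a restriction of an ADE system (§8), so this solves the connection problem for global solutions in all types.

The interior case of (b) and the amplitudes in (c) are Fateev's predictions. The general boundary formula appears to be new even in type $A_n$. Part (c) controls each mode at its own decay rate. This does not follow from linearizing (T): in $E_8$ the largest $L_a$ is more than four times the smallest.

**Corollary 3.** *In any affine type, let $\Lambda$ be a dominant integral weight of $\widehat{\mathfrak g}$ with labels $k_0,\dots,k_l$ and level $k=\sum n_ik_i$. Define $m$ by $p_i(m)=h(k_i+1)/(k+h)$. Then $\Lambda\mapsto w_m$ is a bijection from the irreducible positive energy representations of level $k$ onto the set $\mathcal S_k$ of solutions with all $(k+h)p_i(m)/h\in\mathbb Z_{>0}$.*

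*In the setting of Theorem 2, the amplitudes $\lim_{r\to\infty}\ell_a(w)/K_0(2L_ar)$ generate a ring of functions on $\mathcal S_k$ isomorphic to the level $k$ fusion ring. A solution lies in $\mathcal S_k$ exactly when its amplitudes satisfy the relations of that ring.*

**Sources of the methods.** The Stokes structure in §3 is that of [GH]. The link between minors and Q-systems is in the spirit of [W]. The gauge transformations in §4 are of Noumi–Yamada type [NY]. The scaling limit in §6 is familiar from the ODE/IM correspondence [LZ]. The Riemann–Hilbert formulation follows [D, GIL2].

## 2. Proof of Theorem 1

Put $F(w)=\sum n_ie^{-2\alpha_i(w)}$, so that (T) reads $\Delta w=\nabla F(w)$. The Hessian of $F$ is positive definite and $\log F$ is convex. Moreover $F\ge e^{c|w|}$ and $F-h\ge c|w|^2$. Here $c,C$ denote positive constants.

For two solutions, $d=|w-\tilde w|$ satisfies, as a distribution,

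$$\Delta d\ge0,\qquad\text{and}\qquad\Delta d\ge c^2d\ \text{ on regions where }w,\tilde w\text{ are bounded}. \tag{2.1}$$

We write $\tau=\log(1/r)$ and use dots for $\tau$-derivatives.

**A priori bounds.** Let $x_i=e^{-2\alpha_i(w)}$. Since $\prod x_i^{n_i}=1$, we have $x_{\min}\le1$. Also $\nabla F=-2\sum n_i(x_i-x_{\min})\alpha_i$, and any $l$ of the $\alpha_i$ are independent. Hence $|\nabla F|\ge c(F-h)$. So $u=\log F(w)$ satisfies $\Delta u\ge|\nabla F|^2/F\ge ce^u$ wherever $e^u\ge2h$.

On the disc with centre $t_0$ and radius $R=|t_0|/2$, put
$$U=\log\frac{8R^2}{c(R^2-|t-t_0|^2)^2},\qquad\text{so that}\quad\Delta U=ce^U.$$
At a maximum of $u-U$, either $u\le U$ or $e^u<2h$. Since $U$ is smallest at $t_0$, we get $e^{u(t_0)}\le\max(2h,8/cR^2)$. Thus

$$F(w)\le C(1+r^{-2}),\qquad |w|\le C(1+\max(\tau,0)), \tag{2.2}$$

with $C$ independent of $w$. Apply (2.1) with $\tilde w=0$, and compare with $CK_0(cr)+\varepsilon I_0(cr)$. This gives $|w|\le CK_0(cr)$ for $r\ge1$.

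**Radial symmetry.** The function $v(t)=w(t)-w(e^{\mathrm i\phi}t)$ has mean zero on circles, and $(v,\Delta v)\ge0$. By Wirtinger's inequality, $N(\tau)=\int|v|^2\,d\arg t$ satisfies $\ddot N\ge2N$. By (2.2), $N$ grows at most polynomially. Comparison with $\varepsilon\cosh(\sqrt2\tau)$ gives $N=0$. The radial equation $(rw')'=r\nabla F(w)$ now shows that $w'$ also decays exponentially.

**The slope at zero.** We have $\ddot w=r^2\nabla F(w)$. The function $H=\frac12|\dot w|^2-r^2(F-h)$ satisfies $\dot H=2r^2(F-h)\ge0$.

If $H\to\infty$ as $\tau\to\infty$, then $\frac{d^2}{d\tau^2}|w|^2\ge2|\dot w|^2\to\infty$, contradicting (2.2). So $H$ converges and $\int_0^\infty r^2F\,d\tau<\infty$. Hence $\ddot w$ is integrable and $\dot w$ converges. Then $r^2F$ converges too, necessarily to zero:

$$\dot w\to m,\qquad r^2F(w)\to0. \tag{2.3}$$

This forces $m\in\mathcal A$.

**Uniqueness and continuity.** Take solutions with slopes $m,\tilde m$. Then $d$ is convex in $\tau$, tends to $0$ at $-\infty$, and has asymptotic slope $|m-\tilde m|$. So $0\le\dot d\le|m-\tilde m|$. By (2.1), also $d|_{r=2}\le d|_{r=1}K_0(2c)/K_0(c)$. Together these give

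$$|w-\tilde w|\le C|m-\tilde m|\,(1+\max(\tau,0)). \tag{2.4}$$

**Existence.** Let $m$ be interior. Choose a smooth radial $w^0$ on $\mathbb C^*$, equal to $m\tau$ near $0$ and to $0$ near $\infty$. Let $g=\Delta w^0\in C_c^\infty(\mathbb C^*)$. On radial $v\in H^1(\mathbb C,\mathfrak a)$ consider

$$\int_{\mathbb C}\Big(\tfrac12|\nabla v|^2+F(w^0+v)-h-(g,v)\Big).$$

This functional is finite at $v=0$ because all $p_i>0$. It is coercive and weakly lower semicontinuous, so it has a minimizer $v$. Radial $H^1$ functions are continuous on $\mathbb C^*$ and are $O(\sqrt\tau)$ near $0$. Variations supported in annuli therefore show that $w^0+v$ solves (T), and its slope is $m$.

For $m\in\partial\mathcal A$, take interior points tending to $m$. By (2.4) the corresponding solutions converge to a solution of slope $m$. ∎

## 3. A model system and its Stokes data

In §§3–7 we work in the setting of Theorem 2. We regard $G$ as a matrix group. Representations carry inner products invariant under a compact form containing $\exp(\mathrm i\mathfrak a)$.

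### 3.1 Standard facts

Choose $e_i\in\mathfrak g_{\alpha_i}$ and $f_i=e_i^*$ with $[e_i,f_i]=\alpha_i$, for $0\le i\le l$. After adjusting the phase of $e_0$, there is a unitary involution $\vartheta$ of $\mathfrak g$ with $\vartheta e_i=f_i$ for all $i$ and $\vartheta|_{\mathfrak h}=-1$. Put

$$E=\sum\sqrt{n_i}\,e_i,\qquad \zeta=e^{2\pi \mathrm i/h},\qquad\Pi=e^{2\pi \mathrm i\rho/h}.$$

Then $[E,E^*]=0$ and $\operatorname{Ad}(\Pi)E=\zeta E$.

By Kostant [K], the centralizer $\mathfrak h'$ of $E$ is a Cartan subalgebra, on which $\Pi$ acts as a Coxeter element $\mathsf c$. Since $\mathsf c$ fixes no nonzero vector, $\mathfrak h\perp\mathfrak h'$, and so $\mathfrak h\subset[E,\mathfrak g]$.

For a root $\gamma$ of $\mathfrak h'$ put $Z_\gamma=\gamma(E)$. Then $\gamma(E^*)=\bar Z_\gamma$. The map $\gamma\mapsto Z_\gamma$ is the projection to the Coxeter plane, which has the following structure [S1, FLO, GH].

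* The $Z_\gamma$ lie on $2h$ rays, of arguments $\theta_j=\theta_0+j\pi/h$. Any ray may be numbered $0$. The set $R_j$ of roots on ray $j$ consists of mutually orthogonal roots, and $\mathsf cR_{j+2}=R_j$.
* $R_0\cup\dots\cup R_{h-1}$ is a positive system. Its simple roots are $R_0=\{\gamma_a\}_{a\in I_+}$ and $R_{h-1}=-R_{-1}=\{\gamma_a\}_{a\in I_-}$. In terms of its simple reflections, $\mathsf c=\prod_{I_-}\sigma_a\prod_{I_+}\sigma_a$.
* $|Z_{\gamma_a}|=L_a$.

Let $B_0$ be the Borel subgroup of this positive system. Number the $\gamma_a$ so that its $a$-th fundamental representation is $V_a=V(\varpi_a)^*$, where the $\varpi_a$ are the fundamental weights for $\mathfrak h$. The vector $(L_a)$ is invariant under diagram symmetries, so this choice does not affect it.

Call $\theta$ *generic* if no $\operatorname{Re}(Z_\gamma e^{-\mathrm i\theta})$ vanishes. The roots for which it is positive then define a Borel subgroup $B^\theta$.

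For $m\in\mathfrak h$ and $\eta\in\mathfrak g$, consider on the universal cover of $\mathbb C^*$ the system

$$\Phi'=-(E+m/x+\eta/x^2)\Phi. \tag{3.1}$$

Its formal monodromy is trivial because $m\perp\mathfrak h'$. Put $\Omega_j=(\theta_{j-1}-\frac\pi2,\theta_j+\frac\pi2)$. We use the following standard theory [B, §2], [Si].

There is a unique $G$-valued solution $\Phi_j$ with $\Phi_je^{xE}\to1$ as $x\to\infty$ with $-\arg x\in\Omega_j$. It is holomorphic in $(m,\eta)$. The product $\Phi_je^{xE}$ has an asymptotic expansion in $1/x$, locally uniformly in $(m,\eta)$. Finally,

$$\Phi_{j+1}=\Phi_jS_j,\qquad S_j\in\exp\bigoplus_{\gamma\in R_j}\mathfrak g_\gamma.$$

We also need an elementary estimate.

**Lemma 4.** *Let $y'=(D(u)+K(u))y$ on $[u_0,\infty)$. Suppose $D$ is diagonal in a fixed orthonormal basis, $\operatorname{Re}D\ge0$, and $K$ is integrable. If $y\to v$ and $Dv\equiv0$, then*
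$$|y(u)-v|\le|v|\Big(\exp\int_u^\infty\|K\|-1\Big).$$

*Proof.* The propagator $\mathcal U(u,u')$ of $D$ fixes $v$ and is a contraction for $u\le u'$. Hence $y(u)=v-\int_u^\infty\mathcal U(u,u')K(u')y(u')\,du'$. Apply Gronwall's inequality. ∎

### 3.2 Monodromy

Until the end of §4 we take $\eta=0$. Uniqueness gives $\Pi\Phi_{j+2}(\zeta^{-1}x)\Pi^{-1}=\Phi_j(x)$. Therefore $\Pi S_{j+2}\Pi^{-1}=S_j$ and

$$\Pi\Phi_0(\zeta^{-1}x)=\Phi_0(x)M,\qquad M=S_{-1}^{-1}\Pi S_0^{-1}.$$

All lifts of $\mathsf c$ are conjugate under $\exp\mathfrak h'$, because $1-\mathsf c$ is invertible. So we may choose root homomorphisms $\varphi_a:SL_2\to G$ for the $\gamma_a$ such that $\Pi=\prod_{I_-}\dot\sigma_a\prod_{I_+}\dot\sigma_a$, where $\dot\sigma_a=\varphi_a\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

Put $E_{\gamma_a}=-d\varphi_a\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ for $a\in I_+$, and $E_{-\gamma_a}=d\varphi_a\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ for $a\in I_-$. These $l$ roots represent the $\mathsf c$-orbits. Define the other $E_\gamma$ by $E_{\mathsf c\gamma}=\operatorname{Ad}(\Pi)E_\gamma$, and let $a(\gamma)$ be the index of the orbit of $\gamma$. Then

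$$S_j=\exp\sum_{\gamma\in R_j}\hat s_{a(\gamma)}E_\gamma$$

for entire functions $\hat s_a(m)$, the *Stokes multipliers*. Multiplying out gives $M=M(\hat s)$, where

$$M(s)=\prod_{a\in I_-}\varphi_a\begin{pmatrix}0&-1\\1&s_a\end{pmatrix}\prod_{a\in I_+}\varphi_a\begin{pmatrix}0&-1\\1&s_a\end{pmatrix}. \tag{3.2}$$

By Steinberg [S2, Theorem 7.9], the class of the semisimple part of $M(s)$ defines an isomorphism $\mathbb C^l\to T/W$.

Suppose all $\operatorname{Re}p_i>0$. Let $U_m$ solve
$$U'=-\sum\sqrt{n_i}\,x^{p_i-1}e_iU,\qquad U(0)=1.$$
Then $\Phi^o_m=x^{-m}U_m$ solves (3.1). Its Picard series has the form

$$\Phi_m^o=\Big(\sum_{k\ge0}H_kx^k\Big)x^{-m},\qquad H_0=1,\qquad(k+\operatorname{ad}m)H_k=-EH_{k-1}. \tag{3.3}$$

This continues $\Phi^o_m$ meromorphically to all $m\in\mathfrak h$. Its poles lie on hyperplanes $k+\nu(m)=0$, where $\nu$ runs over a finite set of differences of weights.

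Define $\mathcal C_j(m)$ by $\Phi_j=\Phi^o_m\mathcal C_j$. From (3.3), $\Pi\Phi^o_m(\zeta^{-1}x)=\Phi_m^o(x)e^{2\pi \mathrm i\xi}$. Hence, as in [GH],

$$\mathcal C_0M\mathcal C_0^{-1}=e^{2\pi \mathrm i\xi}. \tag{3.4}$$

### 3.3 The multipliers

**Proposition 5.** *We have $\hat s_a(m)=s_a(m)$. If $v^\gamma$ denotes the $E_\gamma$-coefficient of $v\in\mathfrak h$, then $\ell_{a(\gamma)}(v)=-2\pi \mathrm i\,v^\gamma$. In particular the $\ell_a$ form a basis of $\mathfrak h^*$.*

*Proof.* We use the following theorem of Nakajima [N]; see also [H]. The Kirillov–Reshetikhin characters $Q_{a,k}$, with $Q_{a,0}=1$ and $Q_{a,1}=Q_a$, satisfy

$$Q_{a,k}^2=Q_{a,k+1}Q_{a,k-1}+\prod_{b\sim a}Q_{b,k}, \tag{3.5}$$

where $\sim$ denotes adjacency. Moreover $e^{-k\varpi_a}Q_{a,k}$ converges, as a formal series in $e^{-\alpha_1},\dots,e^{-\alpha_l}$, to a series with constant term $1$.

*Step 1: minors solve (3.5).* Let $v_a\in V_a$ be a $B_0$-highest vector and $v_a^*$ the dual weight vector. Put $D_a(g)=\langle v_a^*,gv_a\rangle$. By [FZ, Theorem 1.17],

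$$D_a(g)D_a(\dot\sigma_a^{-1}g\dot\sigma_a)-D_a(\dot\sigma_a^{-1}g)D_a(g\dot\sigma_a)=\prod_{b\sim a}D_b(g).$$

Write $X=M(s)^{-1}=X_+X_-$, where $X_\pm=\prod_{I_\pm}\varphi_a\left(\begin{smallmatrix}s_a&1\\-1&0\end{smallmatrix}\right)$. For $a\in I_\pm$, the element $X_\mp$ fixes $v_a$ and $v_a^*$, while
$$X_\pm v_a=s_av_a-\dot\sigma_av_a,\qquad v_a^*X_\pm=s_av_a^*+v_a^*\dot\sigma_a^{-1}.$$
So $D_a(X)=s_a$, and

$$D_a(X_\pm g)D_a(gX_\pm)-D_a(g)D_a(X_\pm gX_\pm)=\prod_{b\sim a}D_b(g).$$

Take $g=X_-X^{k-1}$ for $a\in I_+$, and $g=X^{k-1}X_+$ for $a\in I_-$. The identity becomes (3.5) for the numbers $D_a(X^k)$.

*Step 2: the conjugacy class.* Set $s_a=Q_a(\mathsf t)$ with $\mathsf t\in T$. Induction in the domain $\mathbb C[T]$ gives $D_a(X^k)=Q_{a,k}(\mathsf t)$.

Let $\sum d_jz^j$ be the characteristic polynomial of $X$ on $V_a$. Cayley–Hamilton gives $\sum d_jQ_{a,k+j}=0$. Multiply by $e^{-k\varpi_a}$ and let $k\to\infty$ to get $\sum d_je^{j\varpi_a}=0$. By $W$-invariance, every $\mathsf t^\nu$ with $\nu\in W\varpi_a$ is therefore an eigenvalue of $M(s)$ on $V(\varpi_a)$.

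Let $\mathsf t'\in T$ be conjugate to the semisimple part of $M(s)$. Take $\mathsf t$ in the dense set where $\nu\mapsto\mathsf t^\nu$ is injective on the weight lattice. The image of this map is contained in that of $\nu\mapsto\mathsf t'^\nu$, so the latter is injective too. Thus $\mathsf t^\nu=\mathsf t'^{A\nu}$ for an injective endomorphism $A$ of the lattice.

The map $A$ sends the convex hull of $W\varpi_a$ into itself, and $|\det A|\ge1$. So it maps this polytope onto itself and permutes its vertices. The fundamental orbit sums thus agree at $\mathsf t$ and $\mathsf t'$, which gives $\mathsf t'\in W\mathsf t$. By continuity this holds for every $\mathsf t$. Steinberg's theorem and (3.4) now give $\hat s_a=s_a$.

*Step 3: the derivative.* Put $Y_j=\Phi_je^{xE}$, so that $Y_j'=-[E,Y_j]-mY_j/x$. Let $\delta Y_j$ be its derivative at $m=0$ in the direction $v$. For $\gamma\in R_j$ and $z=Z_\gamma x$,

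$$(\delta Y_k)^\gamma=v^\gamma e^{-z}\int_z^\infty e^{z'}\frac{dz'}{z'}\qquad(k=j,j+1).$$

The path ends at an argument slightly above $\pi/2$ for $k=j$, and slightly below $-\pi/2$ for $k=j+1$. By the residue theorem, $(\delta Y_{j+1}-\delta Y_j)^\gamma=-2\pi \mathrm i\,v^\gamma e^{-z}$. Since $Y_{j+1}=Y_je^{-xE}S_je^{xE}$, this also equals $\ell_{a(\gamma)}(v)e^{-z}$.

Finally, the $v^\gamma$ determine $v$, because $\mathfrak h\perp\mathfrak h'$. ∎

**Lemma 6.** *Every Borel subgroup containing $M(s)$ is opposite to $B_0$.*

*Proof.* View it as a point of $G/B_0$ fixed by $M(s)$, and apply the factors of (3.2) one at a time. Factor $a$ lies in $B_0\dot\sigma_aB_0$. It either changes the Bruhat label $u$ to $\sigma_au$ or leaves it unchanged, and the second case requires $\sigma_au<u$.

A nonempty product of distinct simple reflections is not $1$. So the label never changes, and $\sigma_au<u$ for all $a$. Hence $u$ is the longest element. ∎

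## 4. Connection coefficients of the model system

For a root $\beta$ of $\mathfrak h$, put $\hat\beta=\beta(\xi)$ if $\beta>0$ and $\hat\beta=1+\beta(\xi)$ if $\beta<0$. Thus $\hat\alpha_i=p_i/h$. For a root $\mu$ of $\mathfrak h$ define

$$G_\mu(m)=e^{\mu(m\log(h/\kappa)+b_0)}\prod_{\beta:\,(\mu,\beta)>0}\Gamma(\hat\beta)^{(\mu,\beta)}.$$

Let $\theta\in\Omega_j$ be generic, and let $v\in\mathfrak g$ be a highest root vector for $B^\theta$. Let $q_\mu(m)$ be the coefficient in $\operatorname{Ad}(\mathcal C_j(m))v$ of a fixed unit vector of $\mathfrak g_\mu$.

**Proposition 7.** *For $m$ in the interior of $\mathcal A$ we have $|q_\mu(m)|=C\,G_\mu(m)$, with $C>0$ independent of $m$ and $\mu$.*

*Proof.* If $\theta\in\Omega_j\cap\Omega_{j+1}$, then $S_j$ fixes $v$. So we may take the least $j$ with $\theta\in\Omega_j$. After renumbering the rays, $j=0$ and $B^\theta=B_0$. We show that $q_\mu/G_\mu$ is entire, zero-free, of finite order, and periodic in modulus.

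Highest root vectors of opposite Borel subgroups pair nontrivially. So Lemma 6 gives:

(∗) If $gMg^{-1}$ lies in a Borel subgroup containing $T$ whose highest root is $-\mu$, then $\operatorname{Ad}(g)v$ has a nonzero $\mathfrak g_\mu$-component.

Let $\mathcal H$ be the union of the polar hyperplanes of (3.3) and the hyperplanes $\beta(\xi)\in\mathbb Z$. By (3.4) and (∗), $q_\mu/G_\mu$ is holomorphic and nonzero off $\mathcal H$.

*Step 1: behaviour at a wall.* Work in a small complex neighbourhood of a relative interior point of the facet $p_i=0$ of $\mathcal A$. Write $p=p_i$, $\alpha=\alpha_i$, $\mathsf e=\sqrt{n_i}e_i$ and $\mathsf f=f_i/\sqrt{n_i}$. Let $\sigma$ be the linear reflection in $\alpha$. Substitute

$$\tilde\Phi=x^{-m}\exp\Big(-\frac{x^p-1}{p}\,\mathsf e\Big)V$$

in (3.1). The equation for $V$ has coefficients that are holomorphic in $m$ and uniformly $O(x^{\varepsilon-1})$ as $x\downarrow0$. Take the solution with $V(0)=1$. Then $\tilde\Phi$ is holomorphic in $m$, and

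$$\Phi^o_m=\tilde\Phi\exp(-\mathsf e/p). \tag{4.1}$$

This holds for $\operatorname{Re}p>0$ by letting $x\to0$, and in general by continuation.

Hence $\mathcal C_0=\exp(\mathsf e/p)\tilde{\mathcal C}$, with $\tilde{\mathcal C}$ holomorphic and $G$-valued. By (3.4) and continuity, $\tilde{\mathcal C}M\tilde{\mathcal C}^{-1}\in T\exp(\mathbb C\mathsf e)$, also at $p=0$.

Put $k=(\mu,\alpha)$. If $k\le0$, some positive system contains $\alpha$ and has highest root $-\mu$. By (∗), the coefficient $\tilde q_\mu$ of $\operatorname{Ad}(\tilde{\mathcal C})v$ is nonzero. It equals $q_\mu$, because $\mu-\alpha$ is neither a root nor zero. If $k>0$, the most singular term of $q_\mu$ is a nonzero multiple of $p^{-k}\tilde q_{\sigma\mu}$.

So $q_\mu$ is $p^{-\max(k,0)}$ times a unit. The same is true of $G_\mu$. Therefore $q_\mu/G_\mu$ is holomorphic and nonzero near the chosen point.

*Step 2: reflections.* Put $m'=m-p\alpha$ and $g=\exp(p\mathsf f/x)$. We have

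$$\operatorname{Ad}(g)(E+m/x)-g'g^{-1}=E+m'/x,$$

because the coefficient of $\mathsf f/x^2$ is $-p^2+p(p-1)+p=0$. Since $g\to1$ at infinity, $g\Phi_0(x;m)=\Phi_0(x;m')$.

Near the facet and for $p\ne0$, (4.1) characterizes $\Phi^o_m$ as the solution of the form $\Xi_m(1+o(1))$ as $x\downarrow0$, where $\Xi_m=\exp(-x\mathsf e/p)x^{-m}$. A $2\times2$ matrix calculation gives

$$g\,\Xi_m=\Xi_{m'}\mathsf n,\qquad \mathsf n=\exp(-\mathsf e/p)\exp(p\mathsf f)\exp(-\mathsf e/p)=\dot\sigma\,(p/\sqrt{n_i})^{\alpha},$$

with $\dot\sigma$ a unitary lift of $\sigma$. Thus $g\Phi^o_m=\Phi^o_{m'}\mathsf n$, and so $\mathcal C_0(m')=\mathsf n\,\mathcal C_0(m)$. This identity of meromorphic functions holds on all of $\mathfrak h$. It gives

$$|q_{\sigma\mu}(m')|=|p/\sqrt{n_i}|^{k}\,|q_\mu(m)|.$$

The functions $G_\mu$ obey the same rule. In $G_{\sigma\mu}(m')/G_\mu(m)$, the Gamma factors with $\beta\neq\pm\alpha$ cancel, since the reflection permutes the corresponding $\hat\beta$. The remaining ones give $\pm(p/h)^k$. The exponential gives $(h/\sqrt{n_i})^k$, because $(\sigma\mu,m')=(\mu,m)+k$.

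Hence $|q_\mu/G_\mu|(m)$ is invariant under the affine Weyl group, acting on $m$ with fundamental domain $\mathcal A$ and on $\mu$ through its linear part.

Every hyperplane of $\mathcal H$ contains a real point that is equivalent to an interior point of $\mathcal A$ or to a relative interior point of a facet. Near interior points, $\mathcal C_0$ is holomorphic by the definition of $U_m$, and (∗) applies. Near facet points, Step 1 applies. So every $q_\mu/G_\mu$ is entire and zero-free.

*Step 3: growth.* Put $N=1+|m|$. Choose $X=O(N)$ with $[E,X]=-m$. For $|x|\ge N$, the function $e^{-X/x}\Phi_0$ satisfies an equation with coefficient $-E+O(N^2/|x|^2)$.

Let $[E,v]=Zv$. Apply Lemma 4 to $e^{Zx}\operatorname{Ad}(e^{-X/x}\Phi_0)v$ on the ray $x=ue^{-\mathrm i\theta}$. It shows that $\operatorname{Ad}(\Phi_0)v$ is bounded at $u=N^2$. Gronwall's inequality then bounds it by $e^{O(N^2)}$ at $u=1$.

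At distance at least $\varepsilon$ from $\mathcal H$, the operator $(k+\operatorname{ad}m)^{-1}$ has norm $O(1)$ for all $k\ge1$, and norm at most $2/k$ for $k\ge CN$. So (3.3) gives $\|\Phi^o_m(e^{-\mathrm i\theta})^{\pm1}\|\le e^{O(N)}$ there. The usual bound for $1/\Gamma$ now gives

$$|q_\mu/G_\mu|\le e^{O(N^2)} \tag{4.2}$$

at distance at least $\varepsilon$ from $\mathcal H$.

Fix $v_0$ transverse to all hyperplanes of $\mathcal H$. The disc $\{m+zv_0:|z|\le3\}$ meets a bounded number of them. So, for small fixed $\varepsilon$, some circle with $|z|\in[1,2]$ stays at distance at least $\varepsilon$ from $\mathcal H$. By the maximum principle, (4.2) holds everywhere.

*Step 4: conclusion.* A zero-free entire function satisfying (4.2) is the exponential of a polynomial. By Step 2, the real part of this polynomial is lattice-periodic on $\mathfrak a$, hence constant there. The constant is independent of $\mu$ because $W$ is transitive on roots. ∎

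## 5. Proof of Theorem 2(a)

Let $w=w_m$ and $P=e^{-\operatorname{ad}w}E$. Equation (T) reads $(rw')'=-2r[P,P^*]$. This is the compatibility condition of

$$\partial_r\Psi=-(\lambda^{-1}P+\lambda P^*)\Psi,\qquad \lambda\partial_\lambda\Psi=r(\lambda^{-1}P-w'-\lambda P^*)\Psi. \tag{5.1}$$

The map $\Psi(r,\lambda)\mapsto\vartheta\Psi(r,1/\lambda)$ preserves this system.

With $\Phi=e^w\Psi$ and $x=r/\lambda$, the second equation becomes (3.1) with parameters
$$\big(-rw',\ -r^2e^{2\operatorname{ad}w}E^*\big).$$
By (2.3), these tend to $(m,0)$ as $r\to0$. Let $\Psi_j=e^{-w}\Phi_j$ be the resulting canonical solutions at $\lambda=0$, normalized on $\arg\lambda\in\Omega_j$.

**The $\Psi_j$ also solve the first equation.** Write $\Phi_j=(1+\lambda X+O(\lambda^2))e^{-rE/\lambda}$. The second equation gives $[E,X]=w'$. Hence

$$\partial_r\Phi_j\,\Phi_j^{-1}=A+O(\lambda),\qquad A=w'-E/\lambda-\lambda e^{2\operatorname{ad}w}E^*,$$

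and $A$ is the coefficient of the first equation in this gauge. By compatibility, $K=\Phi_j^{-1}(\partial_r\Phi_j-A\Phi_j)$ is independent of $\lambda$. Also $\operatorname{Ad}(e^{-rE/\lambda})K\to0$ along two opposite rays in $\Omega_j$. So $K=0$.

The Stokes factors $\Psi_j^{-1}\Psi_{j+1}$ are therefore independent of $r$. Letting $r\to0$ identifies them with the $S_j$ of §3.2. By Proposition 5, their multipliers are $s_a(m)$.

**The connection matrix.** Since $\vartheta$ exchanges $E$ and $E^*$, the set $\{Z_\gamma\}$ is invariant under complex conjugation. So $-\Omega_j=\Omega_{j'}$ for some $j'$. The canonical solution at $\lambda=\infty$ on $\Omega_j$ is

$$\Psi_j^\infty(r,\lambda)=\vartheta\Psi_{j'}(r,1/\lambda)=e^w(1+O(1/\lambda))e^{-r\lambda E^*}.$$

We claim that

$$\Psi_j^\infty=\Psi_j. \tag{5.2}$$

Take a generic $\theta\in\Omega_j$. Let $v$ be a $B^\theta$-highest vector in any irreducible representation, with $Ev=Zv$. Choose $X=O(|w'|)$ with $[E,X]=w'$. On $\lambda=e^{-u+\mathrm i\theta}$, $u\ge0$, put

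$$y(u)=e^{r(Z/\lambda+\lambda\bar Z)}e^{-\lambda X}e^w\Psi_jv.$$

Then $y\to v$ and $y'=(D+K)y$, where for $r\ge1$

$$D=r\big(\lambda^{-1}(Z-E)-\lambda(\bar Z-E^*)\big),\qquad\|K\|\le Ce^{-u}r(|w|+|w'|).$$

On the eigenspace $E=Z'$ we have $\operatorname{Re}D=2r\sinh u\cdot\operatorname{Re}((Z-Z')e^{-\mathrm i\theta})\ge0$. Lemma 4 and the decay of $w,w'$ give

$$e^{2r\operatorname{Re}(Ze^{-\mathrm i\theta})}\Psi_j(r,e^{\mathrm i\theta})v\to v\qquad(r\to\infty).$$

Apply the same argument to $j'$ and $-\theta$, in the representation twisted by $\vartheta$. It gives the same limit for $\Psi_j^\infty$.

The difference of these two vectors tends to $0$. It solves an equation in $r$ with coefficient
$$2\operatorname{Re}(Ze^{-\mathrm i\theta})-e^{-\mathrm i\theta}E-e^{\mathrm i\theta}E^*+O(|w|).$$
By Lemma 4 with limit $0$, the difference vanishes.

So the constant $\Psi_j^{-1}\Psi_j^\infty$ fixes all $B^\theta$-highest vectors, and lies in the unipotent radical of $B^\theta$. The interval $\Omega_j$ contains two opposite generic directions, whose unipotent radicals intersect trivially. This proves (5.2). ∎

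## 6. Proof of Theorem 2(b)

### Interior points

Here $\ddot w=O(e^{-\varepsilon\tau})$, so $w=-m\log r+b+o(1)$ for some $b\in\mathfrak a$. We must show that $b=b(m)$.

The first equation in (5.1) has integrable coefficients at $r=0$. Let $U(r,\lambda)$ be its solution with $U(0,\lambda)=1$, and put $\Psi^o=U\lambda^m$. The defect of $\Psi^o$ in the second equation solves the first equation and tends to $0$ as $r\to0$. So it vanishes, and $\Psi^o$ solves (5.1). By uniqueness, $\vartheta\Psi^o(r,1/\lambda)=\Psi^o(r,\lambda)$.

Consider $\tilde U_\epsilon(x)=e^b\epsilon^{-m}U(\epsilon x,\epsilon)\epsilon^me^{-b}$ for $0<x\le1$. It equals $1$ at $x=0$, and the coefficient of its equation is

$$-\sum_i\sqrt{n_i}\,x^{p_i-1}\big((1+o(1))e_i+O(\epsilon^{2p_i})f_i\big),$$

uniformly as $\epsilon\to0$. Thus $\tilde U_\epsilon\to U_m$, and so
$$e^{w(\epsilon)}\Psi^o(\epsilon,\epsilon)\to\Phi_m^o(1)e^b.$$
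By continuity in the parameters of (3.1), also $e^{w(\epsilon)}\Psi_j(\epsilon,\epsilon)\to\Phi_m^o(1)\mathcal C_j$.

Since $(\Psi^o)^{-1}\Psi_j$ is constant, we get $\Psi_j=\Psi^oe^{-b}\mathcal C_j$. Then (5.2) gives

$$\mathcal C_j=e^{2b}\,\vartheta(\mathcal C_{j'}).$$

Apply both sides to a highest root vector $v$ for $B^\theta$, and note that $\vartheta v$ is one for $B^{-\theta}$. Proposition 7 gives

$$e^{2\mu(b)}=C\,G_\mu(m)/G_{-\mu}(m)$$

for every root $\mu$, with $C>0$ independent of $\mu$. Replacing $\mu$ by $-\mu$ shows that $C=1$. Taking logarithms gives $b=b(m)$.

### Boundary points

*The component in $\mathfrak a_J^\perp$.* By (2.4), for $i\notin J$ we have $r^2e^{-2\alpha_i(w_{m'})}\le Ce^{-\varepsilon\tau}$ on $\tau\ge0$, uniformly for $m'\in\mathcal A$ near $m$. Hence the limit

$$\lim_{\tau\to\infty}\pi_J(w_{m'}-m'\tau)=\pi_Jw_{m'}|_{\tau=0}-\int_0^\infty\tau\,\pi_J\ddot w_{m'}\,d\tau$$

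exists and is continuous in $m'$. For interior $m'$ it equals $\pi_Jb(m')$. The roots with $\beta(\xi)\in\{0,1\}$ at $m$ lie in $\mathfrak a_J$, so $\pi_J$ removes their terms. The limit at $m$ is therefore $\pi_Jb(m)$.

*The component in $\mathfrak a_J$.* Put $z=(1-\pi_J)(w_m-m\tau)-\rho_J\log\tau-y_J$. Then $z=o(\tau)$, and the definitions of $\rho_J$ and $y_J$ give

$$\ddot z=\tau^{-2}\sum_{j\in J}c_j(1-e^{-2\alpha_j(z)})\alpha_j+O(e^{-\varepsilon\tau}).$$

For large $C$, the function $f=|z|+Ce^{-\varepsilon\tau}$ therefore satisfies $\ddot f\ge\tau^{-2}\psi(z)$ as a distribution. Here $\psi(0)=0$ and
$$\psi(z)=|z|^{-1}\sum_{j\in J} c_j(1-e^{-2\alpha_j(z)})\alpha_j(z)>0\qquad(z\neq0).$$
So $f$ is convex, nonnegative and $o(\tau)$. It decreases to a limit, and $\int^\infty\tau\ddot f<\infty$. A positive limit would give $\ddot f\ge c\tau^{-2}$ for large $\tau$, a contradiction. Hence $z\to0$. ∎

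## 7. Proof of Theorem 2(c)

Put $\Theta(\lambda)=E/\lambda+\lambda E^*$, and define $Y=\Psi_ke^{r\Theta}$ on $\theta_{k-1}<\arg\lambda<\theta_k$. This is a single-valued, sectionally holomorphic function. By the definition of $\Psi_k$ and by (5.2),

$$Y=e^{-w}+O(\lambda)\ \text{ at }0,\qquad Y=e^w+O(1/\lambda)\ \text{ at }\infty.$$

On ray $k$, oriented outwards, $Y_+=Y_-e^{-r\Theta}S_ke^{r\Theta}$.

To isolate the roots on one ray $j$, put $D=e^{r\Theta(e^{\mathrm i\theta_j})}$ and $\hat Y=De^{-w}YD^{-1}$. Then $\hat Y(\infty)=1$ and $\hat Y(0)=\exp(-2DwD^{-1})$. The jump of $\hat Y$ on ray $k$ is $\exp\mathcal J_k$, where

$$\mathcal J_k=\sum_{\gamma\in R_k}s_{a(\gamma)}\,e^{-r|Z_\gamma|(|\lambda|+|\lambda|^{-1}-2\cos(\theta_k-\theta_j))}E_\gamma.$$

The $E_\gamma$ with $\gamma\in R_j$ commute. So the jump on ray $j$ is also the jump of

$$Y_0(\lambda)=\exp\Big(\frac1{2\pi \mathrm i}\int_{\text{ray }j}\frac{\mathcal J_j(\lambda')}{\lambda'-\lambda}\,d\lambda'\Big).$$

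For $\lambda=0$ or $\lambda$ on another ray, $|\lambda'-\lambda|\ge|\lambda'|\sin(\pi/h)$. At such points the exponent is uniformly $O(r^{-1/2})$.

Consequently $\mathcal E=\hat YY_0^{-1}$ has jumps only on the other rays. They have the form $\mathcal E_+=\mathcal E_-(1+V)$ with
$$\|V\|\le Ce^{-\delta r(|\lambda|+1/|\lambda|)}.$$
For fixed $r$, $\mathcal E$ is bounded and equals $1+O(1/\lambda)$ at infinity. Liouville's theorem gives

$$\mathcal E(\lambda)=1+\frac1{2\pi \mathrm i}\int\frac{\mathcal E_-(\lambda')V(\lambda')}{\lambda'-\lambda}\,d\lambda'.$$

The Cauchy operator is $L^2$-bounded on a finite union of rays. Hence
$$\|\mathcal E_--1\|_2\le C\|V\|_2+C\|V\|_\infty\|\mathcal E_--1\|_2.$$
For large $r$ this gives $\|\mathcal E_--1\|_2=O(e^{-\delta r})$. The integral formula then gives $\mathcal E(0)=1+O(e^{-\delta r})$.

Thus $\hat Y(0)=Y_0(0)+O(e^{-\delta r})$, and both matrices tend to $1$. Since $w$ has real eigenvalues, the principal logarithm of $\hat Y(0)$ is $-2DwD^{-1}$. Using $\int_0^\infty e^{-c(u+1/u)}du/u=2K_0(2c)$, we obtain

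$$-2DwD^{-1}=\frac1{\pi \mathrm i}\sum_{\gamma\in R_j}s_{a(\gamma)}e^{2r|Z_\gamma|}K_0(2r|Z_\gamma|)E_\gamma+O(e^{-\delta r}).$$

For $\gamma\in R_j$, the $E_\gamma$-coefficient on the left is $-2e^{2r|Z_\gamma|}w^\gamma$. We have $|Z_\gamma|=L_{a(\gamma)}$, and $-2\pi \mathrm i\,w^\gamma=\ell_{a(\gamma)}(w)$ by Proposition 5. As $j$ is arbitrary, (c) follows. ∎

## 8. Representations, and the remaining affine types

**Proof of Corollary 3.** Irreducible positive energy representations of level $k$ are indexed by the tuples $(k_i)\in\mathbb Z_{\ge0}^{l+1}$ with $\sum n_ik_i=k$. The only relation among the $p_i$ is $\sum n_ip_i=h$. The bijection thus follows from Theorem 1.

In type ADE we have $\xi=(\bar\Lambda+\rho)/(k+h)$, where $\bar\Lambda=\sum_{a\geq1}k_a\varpi_a$. By Theorem 2(c), the amplitudes are $Q_a(t_\Lambda)$, where $t_\Lambda=e^{2\pi \mathrm i\xi}$.

The fusion ring is $R(G)/I_k$, where $I_k$ is the ideal of virtual characters vanishing at all $t_\Lambda$. Its rank is the number of these $\Lambda$ (see [GO, §5], [Mi]). So the $t_\Lambda$ give all its complex points.

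Each $Q_a$ is the character of $V(\varpi_a)$ plus characters of lower highest weight. Hence $R(G)=\mathbb Z[Q_1,\dots,Q_l]$, and evaluation on $\mathcal S_k$ has kernel $I_k$. The last assertion follows because $m\mapsto e^{2\pi \mathrm i\xi}$ embeds $\mathcal A$ in $T/W$. ∎

**Folding.** Let $\Sigma$ be a group of symmetries of an extended ADE diagram. It acts orthogonally on $\mathfrak a$ and preserves $F$. On $\mathfrak a^\Sigma$, equation (T) becomes $\Delta w=\nabla(F|_{\mathfrak a^\Sigma})$. Up to constant rescalings of $t$ and $w$, this is (T) for the projected roots. Every remaining affine diagram arises in this way [OT]:

| Diagram of the projected roots | Folded from the extended diagram of |
|---|---|
| $A_1^{(1)}$ | $A_3$ |
| $B_l^{(1)},\ C_l^{(1)},\ F_4^{(1)},\ G_2^{(1)}$ | $D_{l+1},\ A_{2l-1},\ E_6,\ D_4$ |
| $A_{2l}^{(2)},\ A_{2l-1}^{(2)},\ D_{l+1}^{(2)},\ E_6^{(2)},\ D_4^{(3)}$ | $A_{2l},\ D_{2l},\ D_{l+2},\ E_7,\ E_6$ |

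By Theorem 1, the solutions of the folded system are exactly the $w_m$ with $m\in\mathcal A\cap\mathfrak a^\Sigma$. Theorem 2 gives their asymptotics at both ends.
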